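\documentclass{amsart}
\usepackage{amssymb,amsfonts,hyperref}
\usepackage[margin=2.8cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Exponential mixing without exponential large deviations]{Exponential mixing does not imply exponential large deviations: SRB measures for skew products with Bernoulli base maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that exponential decay of correlations does not imply exponential large deviations bounds for SRB measures. For all finite $r,q$ and all $a>0$ we construct a $C^r$ diffeomorphism of $S^3\times S^2$, a skew product over a solenoid, with a hyperbolic SRB measure which is exponentially mixing of order $q$ for H\"older observables. Nevertheless, the Birkhoff sums of a smooth observable deviate by order $n$ with probability at least $\exp(-n^a)$. In particular, the system is not modelled by a Young tower with exponential tails, so the converse of Young's theorem fails for diffeomorphisms. Nothing worse can happen: for any invariant measure of a Lipschitz map, exponential mixing of order two yields moment estimates of order $\sqrt n$ and stretched exponential concentration. The construction is based on a signed renewal expansion in which the correlations created by long runs cancel exactly.
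\end{abstract}
\maketitle

\section{Introduction and a preview of the main results}

\subsection{Large deviations for skew products}
Let $\tau(\om,x)=(\sigma\om,T_\om x)$ be a skew product with an invariant probability measure $\mu$, and write $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ\tau^j$. An observable $\varphi$ has \emph{exponential large deviations} if for every $\ve>0$ there are $C,c>0$ such that
\begin{equation}\label{LD}
\mu\{|S_n\varphi-n\mu(\varphi)|\ge\ve n\}\le Ce^{-cn},\qquad n\ge1.
\end{equation}
For independent expanding maps such bounds were obtained by Aimino, Nicol and Vaienti \cite{ANV}. Hafouta \cite{Haf} treated dependent maps by two methods, with different outcomes. For $\phi$- or $\psi$-mixing base maps he constructed a martingale approximation, which gives \eqref{LD}. For $\alpha$-mixing base maps he combined correlation estimates with the method of cumulants. This gives only stretched exponential bounds, even if the correlations decay exponentially. It is natural to ask whether such a loss is unavoidable when one argues from decay of correlations.

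\subsection{From decay of correlations to large deviations}
The same question is basic for deterministic systems. Young \cite{Young} proved exponential mixing for SRB measures modelled by aperiodic towers with exponential tails, and Melbourne and Nicol \cite{MN} and Rey-Bellet and Young \cite{RY} proved \eqref{LD} for these measures. Much work has gone into the converse implications. Melbourne \cite{Mel} derived polynomial large deviations from polynomial decay of correlations against bounded test functions. Alves, Freitas, Luzzatto and Vaienti \cite{AFLV} used large deviations to build towers from decay of correlations for nonuniformly expanding maps. They obtained \eqref{LD} from decay against $L^1$, while exponential decay against $L^\infty$ gave a stretched exponential bound, later improved in \cite{AF}. For partially hyperbolic systems see \cite{AM,AMM}.

For diffeomorphisms, mixing can have a rate only for regular test functions, but this weaker hypothesis also has strong consequences. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} showed that an exponentially mixing smooth measure is Bernoulli. Recently Kim and Mor \cite{KM} deduced sub-Gaussian large deviations from exponential mixing for diagonalizable translations on homogeneous spaces. Other implications between statistical properties of smooth systems are studied in \cite{DDKN}. The bound \eqref{LD} can fail for unbounded observables \cite{NT}. As far as we know, however, it was not known whether it can fail for a smooth observable and an exponentially mixing SRB measure, or whether such a measure must have a tower with exponential tails.

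\subsection{The new results and the method of the proofs}
We show that both can fail (Theorem \ref{Main} and Corollary \ref{Tower}). The example is a skew product whose base map is measurably a Bernoulli shift. We also show that stretched exponential bounds always hold (Theorem \ref{Mom}). Thus they are exactly the kind of bound that exponential mixing provides.

\subsubsection{\textbf{A process with long runs}}
The fiber point in our example is sometimes caught near an unstable invariant set, and we call such a stay a run. Runs of length $n$ have probability about $\exp(-n^{a})$. Normally this would force slow decay of correlations. To prevent it, we slightly change the length of a shorter run whenever it is preceded by a specific pattern of other short runs. These changes are arranged so that they cancel the effect of the long run on any $q$ windows of length proportional to $n$.

Two classical devices enter here. One is hiding a digit as a sum of several distant digits, as in the tuplewise independent counterexamples to the central limit theorem \cite{Jan,BP}. The other is inclusion--exclusion in the form of a truncated Hoeffding decomposition.

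\subsubsection{\textbf{Smooth realization}}
The main constraint is that the decision to end a run at age $j$ may look only $O(j)$ steps into the past. Such a decision can be made when the run begins, by displacing the fiber point by $\Lambda^{-j}$, where $\Lambda$ is the expansion rate during a run. For large $\Lambda$ the displacements add up to a $C^r$ function. The discontinuities of the symbolic coding are absorbed by letting the states of the process merge tangentially, as in the branched manifolds of Williams \cite{Wil}.

\section{Preliminaries and main results}

\subsection{Exponential mixing and SRB measures}
Let $f$ be a Lipschitz map of a compact metric space and let $\mu$ be an invariant probability measure. We write $S_n\varphi=\sum_{j<n}\varphi\circ f^j$, and $\|\cdot\|_\alpha$ is the $\alpha$-H\"older norm. Constants $C,c>0$ may change from line to line.

\begin{definition}
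The measure $\mu$ is \emph{exponentially mixing of order $q$} if for every $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
\Big|\int\prod_{i=1}^q\varphi_i\circ f^{t_i}\,d\mu-\prod_{i=1}^q\mu(\varphi_i)\Big|\le Ce^{-cD}\prod_{i=1}^q\|\varphi_i\|_\alpha
\]
whenever $0\le t_1<\dots<t_q$ and $D=\min_i(t_{i+1}-t_i)$.
\end{definition}

An ergodic measure of a $C^2$ diffeomorphism of a closed manifold is \emph{hyperbolic} if it has no zero Lyapunov exponent. It is \emph{SRB} if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds. By \cite{LY}, this absolute continuity is equivalent to the entropy being equal to the sum of the positive exponents. By \cite{PS}, the basin of an ergodic hyperbolic SRB measure has positive volume.

\subsection{Main results}

\begin{theorem}\label{Main}
Let $r,q\ge2$ be integers and let $a>0$. There are a $C^r$ diffeomorphism $f$ of $S^3\times S^2$, which is a skew product over a smooth diffeomorphism of $S^3$, and an $f$-invariant probability measure $\mu$ with the following properties.
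\begin{enumerate}
\item[(i)] $\mu$ is an ergodic hyperbolic SRB measure. It projects to the SRB measure of a solenoid attractor.
\item[(ii)] $\mu$ is exponentially mixing of order $q$.
\item[(iii)] There is a $C^\infty$ function $\varphi$ with $\mu(\varphi)>0$ such that, for all large $n$,
\[
\mu\{S_n\varphi=0\}\ge\exp(-n^a).
\]
\end{enumerate}
\end{theorem}

By \cite{MN,RY}, H\"older observables satisfy \eqref{LD} for systems modelled by a tower with exponential tails in the sense of \cite{Young}. Hence we get the following.

\begin{corollary}\label{Tower}
For every finite $r\ge2$ there is a $C^r$ diffeomorphism with an exponentially mixing hyperbolic SRB measure which is not modelled by a Young tower with exponential tails.
\end{corollary}

The next result shows that the lower bound in Theorem \ref{Main} (iii) has the right form.

\begin{theorem}\label{Mom}
Let $f$ be a Lipschitz map of a compact metric space and let $\mu$ be exponentially mixing of order two. For every $\alpha\in(0,1]$ there is $B>0$ such that, if $\|\varphi\|_\alpha\le1$ and $\mu(\varphi)=0$, then
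\[
\|S_n\varphi\|_{L^p(\mu)}\le p^B\sqrt n\qquad(p\ge2,\ n\ge1).
\]
Consequently $\mu\{|S_n\varphi|\ge x\sqrt n\}\le C\exp(-cx^{1/B})$ for all $x>0$.
\end{theorem}

Theorem \ref{Main} is deduced in Section \ref{Smooth} from the following probabilistic result, which is proved in Sections \ref{Constr} and \ref{Corr}.

\begin{theorem}\label{Symb}
Let $q,A\ge2$ be integers. There are integers $N\ge4$ and $K$, constants $C,c>0$, and a stationary process $(\om_t,X_t)_{t\in\bbZ}$ with values in $\{0,\dots,N-1\}\times\{0,1\}$, whose law $\nu$ has the following properties.
\begin{enumerate}
\item[(i)] The digits $\om_t$ are independent and uniform, $X_0$ is independent of $(\om_t)_{t\ge0}$, and $\nu(X_0=1)\ge3/4$. Almost surely $X_t=1$ for some $t>0$.
\item[(ii)] If $\om_t\in\{0,N-1\}$ then $X_{t+1}=X_t$.
\item[(iii)] On $\{X_0=1\}$, whether $\min\{t>0:X_t=1\}$ equals $j$ is determined by $(\om_t)_{-Kj\le t<j}$ and $(X_t)_{-Kj\le t\le0}$.
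\item[(iv)] Let $I_1,\dots,I_q$ be intervals with at most $k$ sites each and with mutual distances at least $D$. If $\Phi_i$ depends only on the process in $I_i$ and $|\Phi_i|\le1$, then
\[
\Big|\nu\Big(\prod_i\Phi_i\Big)-\prod_i\nu(\Phi_i)\Big|\le C^ke^{-cD}.
\]
\item[(v)] $\nu(X_1=\dots=X_n=0)\ge c\exp(-Cn^{1/A})$ for all $n\ge1$.
\end{enumerate}
\end{theorem}

\section{Construction of the process}\label{Constr}

We describe an algorithm which cuts a sequence of independent uniform digits $\om_0,\om_1,\dots$ into blocks. The \emph{mark} $X_t$ is $1$ if a block begins at $t$, and $0$ otherwise. A \emph{marked word} is a finite string of pairs (digit, mark). The digits $1,\dots,N-2$ are called \emph{normal}.

\subsection{Parameters, hidden digits and nominal lengths}
Choose an integer $m>q$, then an integer $K\ge10m$, and then $\beta>0$, so that
\begin{equation}\label{par}
(q+1)\Big(\frac{2(q+2)}m\Big)^{1/A}+m\Big(\frac6K\Big)^{1/A}\le\frac12,\qquad 4K(q+2)^2\beta^A\le1.
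\end{equation}
Next we take a large integer $n_1$. None of the requirements on $n_1$ will involve $N$, which is chosen last. Put
\[
L_0=n_1,\qquad L_j=L_{j-1}+\lfloor L_{j-1}/m\rfloor,\qquad b_0=0,\qquad b_j=\lfloor\beta L_j^{1/A}\rfloor\quad(j\ge1).
\]
For $L_{j-1}<n\le L_j$ let $p(n)=L_{j-1}$ and $b(n)=b_j$. Then $b$ is nondecreasing and
\[
\beta n^{1/A}-1\le b(n)\le\beta(2n)^{1/A}.
\]

The \emph{hidden digits at time $t$} are
\[
y_i=\sum_{l=1}^{q+1}\om_{t+(q+1)li^A+l}\pmod N,\qquad i\ge1.
\]
We call the $q+1$ sites in this sum the \emph{shares} of $y_i$. Distinct pairs $(i,l)$ give distinct sites, because $l$ is determined by the residue modulo $q+1$. So the $y_i$ are independent, uniform, and independent of $\om_t$. The shares of $y_i$ are more than $i^A$ apart and lie in $(t,t+(q+2)^2i^A]$. By \eqref{par},
\begin{equation}\label{shares}
\text{for $e\ge n_1$, the shares of $y_1,\dots,y_{b(Ke)}$ lie in $(t,t+e/2]$.}
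\end{equation}

Let $w(L_j)=0^{b_j}$ be the word consisting of $b_j$ zeros. For $L_{j-1}<n<L_j$ choose distinct binary words $w(n)$ of length $b_j$ which begin with $0^{b_{j-1}}1$. This is possible for large $n_1$. The \emph{nominal length at $t$} is the largest $n\ge n_1$ such that $y=y_1y_2\dots$ begins with $w(n)$. It is almost surely finite, and for $n>n_1$ it equals $n$ with probability at most $4^{-b(n)}$. If it equals $n$, then the words $w(\cdot)$ with which $y$ begins are exactly $w(n),w(p(n)),w(p(p(n))),\dots,w(n_1)$.

\subsection{Frames and labels}
Let $n>n_0:=Kn_1$ and write
\[
p=p(n),\qquad \ell=\lfloor p/m\rfloor,\qquad\delta=\lceil n/K\rceil.
\]
Then $n-p\le\ell$, and $2\delta+m\le\ell$ for large $n_1$. The \emph{slots} of level $n$ are the integer intervals
\[
[(i-1)\ell+\delta,\ i\ell-\delta),\qquad i=1,\dots,m.
\]

A \emph{frame of level $n$} is a triple $\cC=(n,S',S)$ with $S'\subset S\subset\{1,\dots,m\}$ and $|S|\le q$. Its sign is $\varsigma_\cC=(-1)^{|S\setminus S'|}$. The slots with index outside $S'$ are its \emph{gaps}, and their number is $g=m-|S'|\ge1$. Removing the gaps from $[0,p)$ leaves $g+1$ intervals, the \emph{pieces} of $\cC$.

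The nominal length of each piece except the last is its length. The last piece has the form $[d,p)$. We give it a nominal length $e_\cC$ and an \emph{alternative length} $e'_\cC$:
\[
(e_\cC,e'_\cC)=\begin{cases}(n-d,\ p-d)&\text{if }\varsigma_\cC=1,\\ (p-d,\ n-d)&\text{if }\varsigma_\cC=-1.\end{cases}
\]
All of these lengths lie in $[n/K,n]$.

At most $q$ pieces contain a slot. These and the last piece have nominal length at most $(q+2)n/m$. The other pieces, of which there are at most $m$, have length at most $2\delta\le3n/K$. By \eqref{par}, the nominal lengths $e$ of the pieces of a frame therefore satisfy
\begin{equation}\label{cost}
\sum b(e)\le\tfrac12\beta n^{1/A}.
\end{equation}

We give each piece of each frame a \emph{label}. For a piece of nominal length $e$ this is a word
\[
w(e)\,2\,z\,0\cdots0,
\]
where $z$ is a binary word of length $\lceil\log^2e\rceil$. Only $O(e)$ pieces, over all frames, have nominal length $e$. So for large $n_1$ we can give them distinct words $z$. By \eqref{cost}, again for large $n_1$, we can choose the numbers of final zeros so that
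\begin{equation}\label{total}
\text{the labels of a frame of level $n$ with $g$ gaps have total length $b(n)-3g$.}
\end{equation}
If $y$ begins with the label of a piece, then its nominal length is that of the piece. It follows that $y$ begins with at most one label. The level of a label is the level of its frame.

\subsection{The algorithm}
The algorithm uses, for each frame $\cC$, a set $H_\cC$ of marked words of length $d$, the \emph{histories} of $\cC$. They are defined below.

Suppose that $[0,t)$ has been cut into blocks. If $\om_t\ne1$, the next block is the single site $t$. If $\om_t=1$, the next block is a \emph{run}. It \emph{carries} the label with which the hidden digits at $t$ begin, if there is one. Its \emph{target length} is the nominal length at $t$, with one exception:
\begin{quote}
if the run carries the label of the last piece of a frame $\cC$, and the marked word on $[0,t)$ ends with an element of $H_\cC$, then the target length is $e'_\cC$.
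\end{quote}
A run with target length $e$ ends at the first site $\ge t+e-1$ whose digit is normal.

The ratio of the target and nominal lengths lies in $[1/K,K]$. The next lemma holds for any choice of the sets $H_\cC$.

\begin{lemma}\label{Causal}
Whether a run beginning at $t$ has target length $e$ is determined by the digits in $[t,t+e/2]$ and the marked word on $[t-Ke,t)\cap[0,t)$. The label carried by a run is determined by the digits of the run.
\end{lemma}
\begin{proof}
Whether the nominal length is $e$ is decided by $y_1,\dots,y_{b(2e)}$. A frame whose last piece has nominal or alternative length $e$ has level at most $Ke$. So its labels have length at most $b(Ke)$, and its histories have length at most $Ke$. The first assertion follows from \eqref{shares}. The second follows in the same way, since a run with a label of level $n$ has target length at least $n/K$.
\end{proof}

An \emph{output} is a marked word, consisting of complete blocks, which the algorithm can produce starting from time $0$. By Lemma \ref{Causal}, an output $v$ is produced exactly when the first $|v|$ digits are those of $v$. This has probability $N^{-|v|}$.

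Let $\Gamma_t=1$ if $\om_t\ne1$. Otherwise let $\Gamma_t$ be the length which a run at $t$ would have if its target length were $K$ times the nominal length. The sequence $(\Gamma_t)$ is stationary, and a block beginning at $t$ has length at most $\Gamma_t$. The mean nominal length is bounded uniformly in $N\ge4$, so $\bbE(\Gamma_0-1)\le C/N$ with $C$ independent of $N$. We now fix $N$ so large that, for all $t$ and any choice of the sets $H_\cC$,
\begin{equation}\label{quarter}
\bbP(X_t=0)\le\sum_{j\ge1}\bbP(\Gamma_0>j)\le\tfrac14.
\end{equation}

We define the histories by induction on the level $n$. Call an output \emph{$n$-admissible} if none of its runs carries a label of level $\ge n$. This notion depends only on the histories of levels less than $n$. For large $n_1$, the probability that some $t<n$ has nominal length at least $\delta$ is at most $n\sum_{e\ge\delta}4^{-b(e)}\le1/4$. Together with \eqref{quarter}, this shows that there are at least $\frac12N^{\ell-2\delta}$ outputs of length $\ell-2\delta$ which are $n$-admissible. Fix a set $G_n$ of exactly $N^{\ell-2\delta-1}$ of them.

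For a frame $\cC$ of level $n$, let $H_\cC$ consist of all marked words on $[0,d)$ of the following form.
\begin{itemize}
\item On each gap the word is an element of $G_n$.
\item On each piece except the last, the word is a single block. Its first digit is $1$, its last digit is $2$, and its hidden digits begin with the label of the piece.
\end{itemize}
Such a word contains no label of level greater than $n$.

\begin{lemma}[Screening]\label{Screen}
If $v$ is an output and $h\in H_\cC$, then $vh$ is an output.
\end{lemma}
\begin{proof}
Let $\cC$ have level $n$. We follow the algorithm through the blocks of $h$. A run on a piece does not carry the label of a last piece. So it has its nominal length, and it ends at the prescribed digit $2$.

Inside a gap, the algorithm acts as if it had been started at the beginning of the gap, unless some history test succeeds with a history which extends to the left of the gap. This history would have level less than $n$, because the word on the gap is $n$-admissible. It consists of complete blocks, so it would contain the run on the preceding piece. That run carries a label of level $n$, which is impossible.
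\end{proof}

\section{Multiple correlation estimates via a signed renewal expansion}\label{Corr}

\subsection{The expansion}
We identify a set of marked words with the measure giving weight $N^{-|v|}$ to each of its elements $v$. Measures on marked words are multiplied by concatenation.

Let $R(w,e)$ be the set of blocks which begin with the digit $1$, have hidden digits beginning with $w$, and end at the first normal digit at a site $\ge e-1$, the first site being $0$. In all the cases used below, the shares of $w$ lie in $(0,e/2]$ by \eqref{shares}. So $R(w,e)$ has mass $N^{-1-|w|}$.

Let $I$ be the set of one-site blocks. If the exception in the algorithm is ignored, then, by telescoping, the law of a block is
\[
P=I+R(\emptyset,n_1)+\sum_{n>n_1}\big(R(w(n),n)-R(w(n),p(n))\big).
\]
Let $W_0$ be the same expression with the sum restricted to $n\le n_0$. It is also a probability measure. It is the law obtained when the nominal length is defined using only the words $w(n)$ with $n\le n_0$.

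For a frame $\cC$ whose last piece has label $w_\cC$, put
\[
D_\cC=R(w_\cC,e'_\cC)-R(w_\cC,e_\cC).
\]
This signed measure has total mass zero. Given that an output $v$ has been produced, the law of the next block is
\begin{equation}\label{next}
P+\sum_{\cC:\ v\text{ ends with an element of }H_\cC}D_\cC.
\end{equation}
For $n>n_0$ define
\[
\sigma_n=R(w(n),n)-R(w(n),p(n))+\sum_{\cC\text{ of level }n}H_\cC D_\cC,
\qquad W=W_0+\sum_{n>n_0}\sigma_n.
\]

For a frame of level $n$ and $e\in\{p(n),n\}$, let $T_\cC(e)=H_\cC R(w_\cC,e-d)$. We compute its mass. Each of the $g+1$ initial digits, each of the $g$ final digits and each of the $g$ gaps contributes a factor $1/N$. By \eqref{total}, the labels contribute $N^{-b(n)+3g}$. Thus
\begin{equation}\label{mass}
\text{$T_\cC(e)$ and $R(w(n),e)$ both have mass $N^{-1-b(n)}$.}
\end{equation}
By the choice of $e_\cC$ and $e'_\cC$,
\begin{equation}\label{tau}
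\sigma_n=\tau_n(n)-\tau_n(p(n)),\qquad\text{where}\quad\tau_n(e)=R(w(n),e)-\sum_{\cC\text{ of level }n}\varsigma_\cC T_\cC(e).
\end{equation}
In particular $\sigma_n$ has total variation $O(N^{-b(n)})$, and $W$ has finite total variation.

\begin{lemma}\label{Expand}
If $\Phi$ is a function of the digits and marks in $[0,t)$, then
\begin{equation}\label{exp}
\bbE\Phi=\sum W(v_1)\cdots W(v_j)\,\Phi(v_1\cdots v_j),
\end{equation}
where the sum is over $j\ge1$ and marked words with $|v_1\cdots v_{j-1}|<t\le|v_1\cdots v_j|$.
\end{lemma}
\begin{proof}
Let $F$ be the set of all outputs, including the empty word $1$. By Lemma \ref{Screen}, the outputs which end with an element of $H_\cC$ form the set $FH_\cC$. Splitting off the last block and using \eqref{next}, we get
\[
F=1+FP+\sum_\cC FH_\cC D_\cC=1+FW.
\]
Hence $F=\sum_{j\ge0}W^j$, where each word receives finitely many contributions.

Now split off the block which contains the site $t-1$, and use \eqref{next} again. This gives
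\[
\bbE\Phi=\sum_{|v|<t\le|vu|}F(v)P(u)\Phi(vu)+\sum_\cC\ \sum_{|vh|<t\le|vhu|}F(v)H_\cC(h)D_\cC(u)\Phi(vhu).
\]
In the second sum we may add the terms with $|v|<t\le|vh|$. Indeed, in these terms $\Phi$ does not depend on $u$, and $D_\cC$ has mass zero. All the sums converge absolutely. We obtain $\bbE\Phi=\sum_{|v|<t\le|vv'|}F(v)W(v')\Phi(vv')$, which is \eqref{exp}.
\end{proof}

\subsection{Exact cancellation}

\begin{lemma}\label{Cancel}
There is $\eta>0$ with the following property. Let $n>n_0$, and let $E\subset\{0,1,\dots\}$ be a union of at most $q$ intervals, each having at most $\eta n$ sites. We allow $E=\emptyset$. If $\Psi(v)$ is a bounded function which depends only on $|v|$ and on the digits and marks of $v$ in $E$, then $\sum_v\sigma_n(v)\Psi(v)=0$.
\end{lemma}
\begin{proof}
By \eqref{tau} it is enough to prove this for $\tau_n(e)$, with $e\in\{p(n),n\}$. By \eqref{mass} we may normalize $R(w(n),e)$ and all the $T_\cC(e)$ to be probability measures.

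Under each of them, the part of the word from the site $e-1$ onwards has the same law. It consists of unmarked uniform digits, stopped at the first normal one, and it is independent of the earlier part. Moreover,
\[
\sum_\cC\varsigma_\cC=\sum_{|S|\le q}(1-1)^{|S|}=1.
\]
This proves the lemma for $E=\emptyset$. It remains to compare the marginals on $E\cap[0,e-1)$ when $\eta n\ge1$.

Put $i_0=\lceil(\eta n)^{1/A}\rceil$. If $\eta$ is small enough, then $n\ge1/\eta$ is large and the following hold:
\begin{itemize}
\item $\eta n\le\delta$ and $(q+2)^2i_0^A\le\delta/2$;
\item $w(n)$ and all labels of level $n$ begin with $0^{i_0}$.
\end{itemize}
For the second point, note that a label with nominal length $e'\ge n/K$ begins with $w(p(e'))$, which consists of at least $cn^{1/A}$ zeros.

Consider a condition on a hidden digit $y_i$ with $i>i_0$, in any of the runs on the pieces or in the run $R(w(n),e)$. Each interval of $E$ contains at most one share of $y_i$, so one of its $q+1$ shares is outside $E$. These shares occur in no other condition. Given their sum, any $q$ of them are independent and uniform. Thus all such conditions can be dropped without changing the marginal on $E$. After this, the hidden digits of each of these runs are subject only to $y_1=\dots=y_{i_0}=0$. This condition involves sites within distance $\delta/2$ of the beginning of the run.

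Now consider the zones
\[
Z_i=[(i-1)\ell+\delta-1,\ i\ell-\delta/2],\qquad i=1,\dots,m.
\]
They are contained in $(\delta/2,e-1)$, and their mutual distances are at least $\delta$. Each of our modified measures is a product of laws on the zones and a law on the complement of the zones, and the latter law is always the same. On a zone there are two possible laws.
\begin{itemize}
\item If the slot is not a gap, the law is $\mathsf B$: uniform unmarked digits.
\item If the slot is a gap, the law is $\mathsf G$: an unmarked digit $2$, then a uniform element of $G_n$, then the beginning of a run with $y_1=\dots=y_{i_0}=0$.
\end{itemize}
The measure $R(w(n),e)$ corresponds to $\mathsf B^{\otimes m}$, and $T_\cC(e)$ corresponds to $\mathsf B^{\otimes S'}\otimes\mathsf G^{\otimes(S')^c}$. Expanding $\mathsf B=\mathsf G+(\mathsf B-\mathsf G)$ in every zone gives
\[
\mathsf B^{\otimes m}-\sum_{|S|\le q}\sum_{S'\subset S}(-1)^{|S\setminus S'|}\,\mathsf B^{\otimes S'}\otimes\mathsf G^{\otimes(S')^c}
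=\sum_{|S|>q}(\mathsf B-\mathsf G)^{\otimes S}\otimes\mathsf G^{\otimes S^c}.
\]
The set $E$ meets at most $q$ zones. So each term on the right has a factor $\mathsf B-\mathsf G$ on a zone disjoint from $E$, and its marginal on $E$ vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{Symb}}
Let $\varpi(e)$ be the $W_0$-mass of the words of length $e$. This is a probability distribution with $\varpi(1)>0$. It vanishes for $1<e<n_1$, and
\[
c(2/N)^e\le\varpi(e)\le C(2/N)^e\qquad\text{for }e\ge n_1.
\]
We use the following consequences of Kendall's renewal theorem, see \cite[Theorem 15.1.1]{MT}. The renewal process with increments of law $\varpi$, started at time $-T$, converges as $T\to\infty$ to a stationary renewal process. In the latter, events determined by the renewal points in $(-\infty,0]$ and in $[D,\infty)$ have covariance at most $Ce^{-cD}$.

Fix $k\ge1$. For $\varpi(e)>0$ let $Q_e$ be the restriction of
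\[
W_0+\sum_{n_0<n<k/\eta}\sigma_n
\]
to the words of length $e$, divided by $\varpi(e)$. By Lemma \ref{Cancel} with $E=\emptyset$, this signed measure has total mass one. The measure $|\sigma_n|$ charges only lengths $e\ge n_1$, and its mass on length $e$ is at most $CN^{-b(n)}(2/N)^{\max(e-n,0)}$. Hence
\begin{equation}\label{TV}
\|Q_e\|\le CN^{\min(e,k/\eta)}.
\end{equation}

Start the algorithm at time $-T$. Let $|\Phi|\le1$ depend on the process in at most $q$ intervals, which we call windows, each with at most $k$ sites. In \eqref{exp}, fix the lengths of all the words $v_i$. By Lemma \ref{Cancel}, the terms $\sigma_n$ with $n\ge k/\eta$ can be deleted from each factor $W$ in turn. Therefore
\begin{equation}\label{ren}
\bbE\Phi=\mathbf E\widetilde\Phi.
\end{equation}
Here $\mathbf E$ is the expectation for the renewal process started at $-T$. The function $\widetilde\Phi$ of the renewal points is obtained by integrating $\Phi$ against the product of the measures $Q_e$ over the renewal intervals, $e$ being the length of the interval.

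Intervals which miss the windows contribute a factor one. At most $qk$ intervals meet the windows, and for these the numbers $\min(e,k/\eta)$ add up to at most $q(k+2k/\eta)$. So \eqref{TV} gives $|\widetilde\Phi|\le C^k$.

It follows from \eqref{ren} that the finite-dimensional distributions converge as $T\to\infty$ to those of a stationary law $\nu$. Formula \eqref{ren} holds for $\nu$ with the stationary renewal process. We check the five properties.

For (iv), consider the event that all the renewal intervals meeting a window $I_i$ lie within distance $D/3$ of it, for every $i$. Its complement has probability at most $Ce^{-cD}$. On this event the function associated with $\prod\Phi_i$ is $\prod\widetilde\Phi_i$, and $\widetilde\Phi_i$ is determined by the renewal points within distance $D/3$ of $I_i$. Since all these functions are bounded by $C^k$, property (iv) follows from the mixing of the renewal process.

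Property (ii) holds because a run begins with the normal digit $1$ and ends with a normal digit. Property (iii) follows from Lemma \ref{Causal}. Both are constraints on finitely many coordinates at a time, so they pass to the limit.

Before taking the limit, $X_0$ is a function of the digits at negative times. This and \eqref{quarter} give the first assertions of (i). The last one follows from
\[
\nu(X_1=\dots=X_n=0)\le\sum_{j\ge n}\bbP(\Gamma_0>j)\to0.
\]

Finally, let $j$ be minimal with $L_j\ge K(n+1)$. Suppose that $X_0=1$, $\om_0=1$, and the hidden digits at $0$ begin with $0^{b_j}$. Then the target length of the run is at least $n+1$. This event has probability at least $\frac34N^{-1-b_j}$, which proves (v). \qed

\section{Smooth realization: proof of Theorem \ref{Main}}\label{Smooth}

Take the process of Theorem \ref{Symb} with $1/A<a$.

\subsection{The base map}
We use the Smale solenoid of degree $N$ in $S^3$. It is given on an unknotted solid torus $U$ by
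\[
\Theta(x,\zeta)=\big(Nx,\ \tfrac12e^{2\pi ix}+\ve e^{2\pi ikx}\zeta\big),\qquad x\in\bbR/\bbZ,\quad|\zeta|\le1,
\]
with small $\ve>0$. The image of the core is the $(N,1)$ torus knot, which is unknotted. So for the integer $k$ which matches the framings, $\Theta$ extends to a smooth diffeomorphism of $S^3$. Let $\cS=\bigcap_{n\ge0}\Theta^nU$.

A sequence of digits $\om$ determines a point $z(\om)\in\cS$ by
\[
x_t:=x(\Theta^tz(\om))=\sum_{i\ge0}\om_{t+i}N^{-i-1},\qquad t\in\bbZ.
\]
Uniform digits give the SRB measure of $\cS$. Its entropy is $\log N$, and its exponents are $\log N,\log\ve,\log\ve$.

Fix a smooth cutoff function supported in the interior of $U$ and equal to $1$ on $\cS$. We regard a function of $x$ as a function on $S^3$ by multiplying it by this cutoff. A function of $x_{-i}$ is then a function of $x$ composed with $\Theta^{-i}$. This composition increases $C^r$ norms by a factor of at most $C^i$.

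\subsection{The invariant set}
Let $|x|$ be the distance from $x$ to $0$ in $\bbR/\bbZ$. Let $\gamma>\max(r,3)$ be an even integer, to be chosen large, and put $\Lambda=N^\gamma$. Fix smooth functions $\chi,\vartheta$ on $\bbR/\bbZ$ and $\rho$ on $\bbR$ as follows.
\begin{itemize}
\item $\chi(x)=(N|x|)^\gamma$ for $|x|\le1/N$, and $1\le\chi\le2$ elsewhere.
\item $0\le\vartheta\le1$, with $\vartheta=0$ for $|x|\le N^{-2}/2$ and $\vartheta=1$ for $|x|\ge N^{-2}$.
\item $0\le\rho\le1$, with $\rho=0$ on $(-\infty,1/4]$ and $\rho=1$ on $[3/4,\infty)$.
\end{itemize}
Only $\chi$ depends on $\gamma$. Note that $\chi(Nx)=\Lambda\chi(x)$ for $|x|\le N^{-2}$.

With $J_t=\min\{j\ge0:X_{t+j}=1\}$, put
\[
u_t=\Lambda^{-J_t}\chi(x_{t+J_t}),\qquad s_t=\sum_{i\ge1}10^{1-i}\vartheta(x_{t-i})X_{t-i},\qquad\pi(\om,X)=(z(\om),u_0,s_0).
\]
The coordinate $u$ stores the end of the current run, and $s$ records the past marks. We will construct fiber maps which send $(u_0,s_0)$ to $(u_1,s_1)$. All identities below hold $\nu$-almost surely.

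Let $\theta(x,u)=\vartheta(x)\rho(u/\chi(x))$. This function is smooth, since $\vartheta$ vanishes near the zero of $\chi$.

\begin{lemma}\label{theta}
We have $\theta(x_0,u_0)=\vartheta(x_0)X_0$ and $\partial_u\theta(x_0,u_0)=0$.
\end{lemma}
\begin{proof}
We may assume that $|x_0|>N^{-2}/2$. If $X_0=1$, then $u_0/\chi(x_0)=1$. If $X_0=0$ and $\om_0$ is normal, then $u_0/\chi(x_0)\le2/\Lambda\le1/8$. If $X_0=0$ and $\om_0$ is not normal, then $J_0\ge2$ by Theorem \ref{Symb} (ii). Hence
\[
u_0/\chi(x_0)\le2\Lambda^{-2}(2N)^\gamma=2(2/N)^\gamma\le1/8.
\]
In each case $\rho$ is constant, and equal to $X_0$, near $u_0/\chi(x_0)$.
\end{proof}

\begin{lemma}\label{h}
If $\gamma$ is large enough, there is a $C^r$ function $h$ on $S^3\times\bbR$ such that on $\{X_0=1\}$,
\[
h(z(\om),s_1)=u_1\qquad\text{and}\qquad\partial_sh(z(\om),s_1)=0.
\]
\end{lemma}
\begin{proof}
Let $\mathcal V_j$ be the set of values $v$ which $((\om_t)_{-Kj\le t<j},(X_t)_{-Kj\le t\le0})$ takes with positive probability on the event
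\[
\{X_0=1,\ \min\{t>0:X_t=1\}=j\}.
\]
Denote the marks of $v$ by $X^v_t$. Let $I_v$ be the $N$-adic interval of length $N^{-(K+1)j}$ given by the digits of $v$. Define functions on $S^3$ by
\[
\Xi_v=\mathbf 1_{I_v}(x_{-Kj})\,\chi\big(N^{(K+1)j}x_{-Kj}\big),\qquad s_v=\sum_{i=0}^{Kj}10^{-i}\vartheta(x_{-i})X^v_{-i}.
\]
The function $\Xi_v$ is $C^r$, because $\chi$ vanishes to order $\gamma>r$ at $0$. Put
\[
h(z,s)=\sum_{j\ge1}\sum_{v\in\mathcal V_j}\Lambda^{1-j}\,\Xi_v(z)\Big(1-\rho\big(10^{Kj}|s-s_v(z)|\big)\Big).
\]
The $j$-th inner sum has $C^r$ norm at most $C^j\Lambda^{1-j}\|\chi\|_{C^r}$, where $C$ does not depend on $\gamma$. So the series converges in $C^r$ when $\gamma$ is large.

Suppose that $X_0=1$, and let $v\in\mathcal V_j$ satisfy $\Xi_v(z(\om))\ne0$. Then the digits of $v$ agree with $\om$, and $\Xi_v(z(\om))=\chi(x_j)$. If the marks also agree, then $|s_1-s_v|\le10^{-Kj}/9$.

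Otherwise let $-i$ be the latest time at which the marks differ. Then $1\le i\le Kj$. Both sequences of marks satisfy Theorem \ref{Symb} (ii) and agree at $-i+1$. So $\om_{-i}$ is normal and $\vartheta(x_{-i})=1$. Therefore
\[
|s_1-s_v|\ge\tfrac89 10^{-i}\ge\tfrac89 10^{-Kj}.
\]

Thus the last factor in the definition of $h$ is locally constant in $s$ at $s_1$. It equals $1$ if the marks agree and $0$ if they do not. By Theorem \ref{Symb} (iii), exactly one $v$ agrees with $(\om,X)$, and for it $j=\min\{t>0:X_t=1\}$. Hence $h(z(\om),s_1)=\Lambda^{1-j}\chi(x_j)=u_1$.
\end{proof}

\subsection{The fiber maps}
Put $\lambda=\Lambda^{-3}$. For $z\in S^3$ define $T_z=T''_z\circ T'_z$ on $\bbR^2$ by
\begin{align*}
T'_z(u,s)&=\big(u,\ s/10+\theta(x,u)\big),\\
T''_z(u,s)&=\Big((1-\rho(s))\Lambda u+\rho(s)\big[h(z,s)+\lambda(u-\chi(x))\big],\ s\Big).
\end{align*}
Each of these two maps fixes one coordinate and is affine with positive slope in the other. So it is a diffeomorphism, and so are its convex combinations with the identity.

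Cut off the vector fields which generate these two isotopies outside a large disc. This yields a $C^r$ family of compactly supported diffeomorphisms which agree with $T_z$ on $[-3,3]^2$. We extend them to $S^2$ and keep the notation $T_z$. Then
\[
f(z,y)=(\Theta z,T_zy)
\]
is a $C^r$ diffeomorphism of $S^3\times S^2$. Note that $(u_0,s_0)\in[0,2]^2$.

\begin{lemma}\label{conj}
We have $T_{z(\om)}(u_0,s_0)=(u_1,s_1)$. The derivative of $T_{z(\om)}$ at this point is the diagonal matrix with entries $\kappa$ and $1/10$, where $\lambda\le\kappa\le\Lambda$. Moreover $\kappa=\lambda$ if $X_0=1$ and $\om_0$ is normal.
\end{lemma}
\begin{proof}
By Lemma \ref{theta}, $T'_z(u_0,s_0)=(u_0,s_1)$, with derivative $\operatorname{diag}(1,1/10)$. For $T''_z$ there are three cases.

If $X_0=0$, then $s_1\le1/9$, so $\rho$ vanishes near $s_1$. The first coordinate of the image is $\Lambda u_0=u_1$.

If $X_0=1$ and $\vartheta(x_0)=1$, then $s_1\ge1$, so $\rho=1$ near $s_1$. Since $u_0=\chi(x_0)$, the first coordinate is $h(z,s_1)=u_1$. This case includes all normal digits $\om_0$.

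If $X_0=1$ and $\vartheta(x_0)<1$, then $|x_0|<N^{-2}$. So $\om_0$ is not normal, and $X_1=1$. Hence $u_1=\chi(Nx_0)=\Lambda u_0$. The two expressions interpolated in the definition of $T''_z$ are then both equal to $u_1$.

In all three cases the derivative of the first coordinate with respect to $s$ vanishes. In the last two we use Lemma \ref{h} for this. Its derivative with respect to $u$ is $\kappa=(1-\rho(s_1))\Lambda+\rho(s_1)\lambda$.
\end{proof}

\subsection{Completion of the proof}
By Lemma \ref{conj}, $\pi$ intertwines the shift with $f$. So $\mu=\pi_*\nu$ is $f$-invariant.

\emph{Mixing.} If two sequences agree on $[-k,k]$, then their images under $\pi$ are at distance at most $Ce^{-ck}$. This is clear for $z$ and $s_0$. For $u_0$, either $J_0\le k/2$, in which case the two values of $x_{J_0}$ differ by at most $N^{-k/2}$, or both values of $u_0$ are at most $2\Lambda^{-k/2}$.

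Thus, for an $\alpha$-H\"older function $\varphi_i$, the function $\varphi_i\circ\pi$ is within $Ce^{-c\alpha k}\|\varphi_i\|_\alpha$ of a function of the coordinates in $[-k,k]$. Apply Theorem \ref{Symb} (iv) with $k$ a sufficiently small multiple of $D$. This proves Theorem \ref{Main} (ii). In particular $\mu$ is ergodic.

\emph{The SRB property.} The derivative of $f$ is block triangular. So the exponents of $\mu$ are those of the base, together with $-\log10$ and $\int\log\kappa\,d\nu$. The event that $X_0=1$ and $\om_0$ is normal has probability at least $3/8$. Hence
\[
\int\log\kappa\,d\nu\le\log\Lambda+\tfrac38\log\lambda<0.
\]
So $\mu$ is hyperbolic, and its only positive exponent is $\log N$. Its entropy is at least that of its projection to $\cS$, which is $\log N$. By Ruelle's inequality the entropy equals $\log N$. By \cite{LY}, $\mu$ is an SRB measure.

\emph{Large deviations.} Let $\varphi$ be a smooth function which equals $\theta(x,u)$ on $\cS\times[0,2]^2$. By Lemma \ref{theta}, $\varphi\circ\pi=\vartheta(x_0)X_0$, and so $\mu(\varphi)>0$. By stationarity and Theorem \ref{Symb} (v),
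\[
\mu\{S_n\varphi=0\}\ge\nu(X_0=\dots=X_{n-1}=0)\ge c\exp(-Cn^{1/A}).
\]
Since $1/A<a$, this proves (iii). \qed

\section{Moment estimates from exponential mixing: proof of Theorem \ref{Mom}}

As in the Hoffmann-J{\o}rgensen inequality, the idea is that a large sum contains either one very large block or two large blocks which are far apart.

Write $S_n=S_n\varphi$, and let $\|\cdot\|_p$ denote the $L^p(\mu)$ norm for $p\ge2$. Since $f$ is Lipschitz, the $\alpha$-H\"older norm of $|S_n|^p$ is at most $2pn^pe^{C_1n}$ for some constant $C_1$. By exponential mixing there is an integer $g\ge1$, independent of $n$ and $p$, such that for $t\ge gn$,
\[
\int|S_n|^p\cdot|S_n|^p\circ f^t\,d\mu\le\|S_n\|_p^{2p}+Cp^2n^{2p}e^{-n}.
\]
Put $Y_i=|S_n|\circ f^{in}$. Since $ne^{-n/2p}\le p$, we get for $|i-j|\ge g$ that
\[
\|\min(Y_i,Y_j)\|_{2p}\le\|S_n\|_p+Cp.
\]

Fix an integer $H\ge(4g)^4$. Comparing each of $Y_0,\dots,Y_{H-1}$ with the largest of them gives
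\[
|S_{Hn}|\le2g\max_iY_i+H\max_{|i-j|\ge g}\min(Y_i,Y_j).
\]
The $L^{2p}$ norm of a maximum of $M$ nonnegative functions is at most $M^{1/2p}\le M^{1/4}$ times the largest of their norms. Therefore
\[
\|S_{Hn}\|_{2p}\le\tfrac12H^{1/2}\|S_n\|_{2p}+H^{3/2}\big(\|S_n\|_p+Cp\big).
\]

Let $M_p=\sup_{j\ge0}H^{-j/2}\|S_{H^j}\|_p$. The correlations are summable, so $M_2\le C$. By induction on $j$, the last display gives
\[
M_{2p}\le\max\{1,\ 2H(M_p+Cp)\}.
\]
Hence $M_p\le p^{B'}$ for some $B'$ and all $p\ge2$. Writing a general $n$ in base $H$ gives $\|S_n\|_p\le CM_p\sqrt n\le p^B\sqrt n$ for some $B$. The tail bound follows from Markov's inequality with $p=(x/e)^{1/B}$ when this number is at least $2$, and it is trivial otherwise. \qed

\section{The scope of the results, a short discussion}

\subsection{Skew products over a Bernoulli shift}
Over the solenoid, $f$ is a random dynamical system driven by independent digits. Its fiber maps are diffeomorphisms which depend on the whole sequence $\om$ in a H\"older continuous way. They contract on average along $\mu$, and they expand during the runs. So they are outside the class of expanding cocycles of \cite{Haf}, and there is no conflict with the exponential concentration inequality proved there. The example shows that such an inequality cannot be derived from exponential mixing of a fixed order, even for a smooth skew product over independent digits.

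\subsection{What is not proved}
The constant $K$ depends on $q$ and $a$, and $\Lambda$ depends on $K$ and $r$. Thus the construction gives neither a $C^\infty$ diffeomorphism nor a single measure which is exponentially mixing of all orders. It also uses five dimensions. We do not know whether Theorem \ref{Main} remains true in the $C^\infty$ category, for mixing of all orders, or on surfaces.

\begin{thebibliography}{99}
\bibitem{AF} R. Aimino and J. M. Freitas, \emph{Large deviations for dynamical systems with stretched exponential decay of correlations}, Port. Math. 76 (2019).
\bibitem{ANV} R. Aimino, M. Nicol and S. Vaienti, \emph{Annealed and quenched limit theorems for random expanding dynamical systems}, Probab. Theory Related Fields 162 (2015).
\bibitem{AFLV} J. F. Alves, J. M. Freitas, S. Luzzatto and S. Vaienti, \emph{From rates of mixing to recurrence times via large deviations}, Adv. Math. 228 (2011).
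\bibitem{AM} J. F. Alves and J. S. Matias, \emph{From decay of correlations to recurrence times in systems with contracting directions}, arXiv:2401.06024.
\bibitem{AMM} J. F. Alves, J. S. Matias and I. Melbourne, \emph{Martingale methods for maximal large deviations and Young towers}, arXiv:2605.05968.
\bibitem{BP} R. C. Bradley and A. R. Pruss, \emph{A strictly stationary, $N$-tuplewise independent counterexample to the central limit theorem}, Stochastic Process. Appl. 119 (2009).
\bibitem{DDKN} D. Dolgopyat, C. Dong, A. Kanigowski and P. N\'andori, \emph{Flexibility of statistical properties for smooth systems satisfying the central limit theorem}, Invent. Math. 230 (2022).
\bibitem{DKRH} D. Dolgopyat, A. Kanigowski and F. Rodriguez Hertz, \emph{Exponential mixing implies Bernoulli}, Ann. of Math. 199 (2024).
\bibitem{Haf} Y. Hafouta, \emph{Large deviations, moment estimates and almost sure invariance principles for skew products with mixing base maps and expanding on the average fibers}, arXiv:2109.11073.
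\bibitem{Jan} S. Janson, \emph{Some pairwise independent sequences for which the central limit theorem fails}, Stochastics 23 (1988).
\bibitem{KM} T. Kim and R. Mor, \emph{Large deviations and applications in homogeneous dynamics}, arXiv:2610.32814.
\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. Part I}, Ann. of Math. 122 (1985).
\bibitem{Mel} I. Melbourne, \emph{Large and moderate deviations for slowly mixing dynamical systems}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{MN} I. Melbourne and M. Nicol, \emph{Large deviations for nonuniformly hyperbolic systems}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{MT} S. P. Meyn and R. L. Tweedie, \emph{Markov Chains and Stochastic Stability}, Springer, 1993.
\bibitem{NT} M. Nicol and A. T\"or\"ok, \emph{A note on large deviations for unbounded observables}, Stoch. Dyn. 20 (2020).
\bibitem{PS} C. Pugh and M. Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989).
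\bibitem{RY} L. Rey-Bellet and L.-S. Young, \emph{Large deviations in non-uniformly hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Wil} R. F. Williams, \emph{Expanding attractors}, Publ. Math. IH\'ES 43 (1974).
\bibitem{Young} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998).
\end{thebibliography}
\end{document}
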